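\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Riesz transforms have the law of orthogonal martingales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
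For every real $f\in L^2(\T^n)$, the pair $(f,R_jf)$ has the same law as
the terminal value of two orthogonal martingales, the second
differentially subordinate to the first. No conditional expectation is
involved. For $n\ge2$, every such terminal law is a limit of laws of
pairs $(f,R_jf)$. Thus an integral inequality, convex or not, holds for
a Riesz transform on $\R^n$, $n\ge2$, exactly when it holds for these
martingales, and its best constant does not depend on $n$. We deduce the
sharp distribution bound for Riesz transforms of sets. We also show that
the best constant in Kolmogorov's $L^1\to L^p$ inequality is the same
for all $n\ge2$ and is strictly larger than Davis's constant for the
conjugate function.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Davis \cite{Davis74} found the best weak-type $(1,1)$ constant for the
conjugate function $H$ by using the fact that $(f,Hf)$ is distributed as
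a stopped planar Brownian motion. This fact turns every inequality for
Brownian motion into one for $H$. Janakiraman \cite{Janakiraman} obtained
the best weak-type $(p,p)$ constants $K_p$, $1\le p\le2$, and showed that
they remain valid for orthogonal martingales under differential
subordination.

For the Riesz transforms $R_j$, the available substitute has been the
representation of Gundy and Varopoulos \cite{GV}. In the form used by
Ba\~nuelos and Wang \cite{BW}, it expresses $R_jf$ as a
\emph{conditional expectation} of such a martingale. Like the method of
rotations \cite{IM}, it transfers inequalities that are convex in $R_jf$;
see also \cite{Osekowski}. Weak-type inequalities are not convex, and
their sharp form stayed open for a long time \cite[Problem~7]{Banuelos}.
Ouyang, Spector and Stockdale \cite{OSS} recently proved a dimension-free
weak-type $(1,1)$ bound. Ba\~nuelos, Hormozi and Volberg then showed that
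the best constant for $R_j$ is Davis's \cite{BHV}, and that it is $K_p$
for $1\le p\le2$ \cite{BHVp}. The first of these two papers treats one
Bellman function, harmonic in a strip and independent of the second
variable outside it. The second superposes translates of that function.

Here we remove the conditional expectation altogether. All inequalities
for orthogonal martingales under differential subordination pass to
$R_j$, and in dimensions $n\ge2$ there are no others.

All functions are real-valued. We write $\mu$ for Lebesgue measure on
$\R^n$ and for normalized Haar measure on $\T^n=(\R/2\pi\Z)^n$. The
transform $R_j=-\partial_j(-\Delta)^{-1/2}$ has multiplier
$-i\xi_j/|\xi|$ and annihilates constants on $\T^n$. A \emph{subordinate
pair} is a pair $(X,Y)$ of continuous $L^2$-bounded martingales such that
$X_0$ is a constant, $Y_0=0$, and
\begin{equation}\label{eq:pair}
 \langle X,Y\rangle=0,\qquad
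 \langle X\rangle-\langle Y\rangle\ \text{ is nondecreasing}.
\end{equation}
Its \emph{terminal law} is the law of $(X_\infty,Y_\infty)$. The pair is
\emph{bounded} if $X$ and $Y$ are uniformly bounded.

\begin{theorem}\label{thm:main}
Let $n\ge1$ and $1\le j\le n$.
\begin{enumerate}
\item[\rm(a)] For every $f\in L^2(\T^n)$, the law of $(f,R_jf)$ under
$\mu$ is the terminal law of a subordinate pair with $X_0=\int f\,d\mu$.
\item[\rm(b)] Let $n\ge2$. For every bounded subordinate pair there are
trigonometric polynomials $f_k$ on $\T^n$ such that $f_k$ and $R_jf_k$
are uniformly bounded and the laws of $(f_k,R_jf_k)$ converge weakly to
the terminal law.
\end{enumerate}
\end{theorem}

By stopping, every terminal law is a limit of terminal laws of bounded
pairs. So the weak closure of the set of laws of $(f,R_jf)$ is the same
in all dimensions $n\ge2$. The next statement expresses this in terms of
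inequalities, and includes Euclidean space.

\begin{theorem}\label{thm:transfer}
Let $\Lambda\subset\R$ be a closed set containing $0$. Let
$\alpha:\Lambda\to[0,\infty)$ be continuous with $\alpha(0)=0$, and let
$\beta:\R^2\to[0,\infty]$ be lower semicontinuous. Suppose that
\begin{equation}\label{eq:martingale-ineq}
 \E\,\beta(X_\infty,Y_\infty)\le\E\,\alpha(X_\infty)
\end{equation}
for all bounded subordinate pairs with $X_\infty\in\Lambda$. Then, for
every $n\ge1$, on $\Omega=\T^n$ and on $\Omega=\R^n$,
\begin{equation}\label{eq:riesz-ineq}
 \int_\Omega\beta(f,R_jf)\,d\mu\le\int_\Omega\alpha(f)\,d\mu
\end{equation}
for all bounded compactly supported $f$ with values in $\Lambda$.
Conversely, if \eqref{eq:riesz-ineq} holds for all these $f$ on one of
the two spaces, in one dimension $n\ge2$, then
\eqref{eq:martingale-ineq} holds for all these pairs.
\end{theorem}

With $\alpha=K_p|x|^p$ and $\beta=\one_{\{|y|>1\}}$, Janakiraman's
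martingale inequality gives back the weak-type bounds for $R_j$ in
\cite{BHV,BHVp}. Our proofs do not use those bounds.

The analytic content of both theorems is a Jensen inequality, which we
prove in a geometric setting. Let $M$ be a closed connected Riemannian
manifold with normalized volume $\mu$. Let $V$ be a Killing vector field
with $|V|\le1$, and put
\begin{equation}\label{eq:operators}
 A=(-\Delta)^{1/2},\qquad R=-VA^{-1},\qquad R\one=0.
\end{equation}
The case $M=\T^n$, $V=\partial_j$ gives $R_j$. Call a function $u(x,y)$
on an open subset of $\R^2$ \emph{admissible} if it is subharmonic and
$\partial_x^2u\ge0$ in the sense of distributions.

\begin{theorem}\label{thm:jensen}
Let $f\in C^\infty(M)$, and let $u$ be admissible on a convex open set
containing the range of $(f,Rf)$. Then
\begin{equation}\label{eq:jensen}
 \int_Mu(f,Rf)\,d\mu\ge u\Bigl(\int_Mf\,d\mu,\,0\Bigr).
\end{equation}
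\end{theorem}

On $\T^n$ with $n\ge2$, admissibility is what one obtains by testing
\eqref{eq:jensen} on plane waves. Theorem~\ref{thm:jensen} is thus an
analogue, for the constraint $g=R_jf$, of the statement that rank-one
convexity implies quasiconvexity. For gradients that statement fails in
general \cite{Sverak} and holds in special cases, such as \cite{Muller}.

We take from \cite{BHV} the plan of regularizing the functional and
studying the Euler equation of an extremal function, and from
\cite{BHVp} the constraint on the mean. The new step is the construction,
for an arbitrary admissible $u$, of a monotone map of the plane against
which the Euler equation can be tested. It comes from the invariant
density of an auxiliary elliptic operator, and it forces every critical
point to be constant.

\subsection{Two sharp inequalities}

Stein and Weiss \cite{SW} proved that
$\mu\{|H\one_E|>\lambda\}=2\mu(E)/\sinh(\pi\lambda)$ for every
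$E\subset\R$ of finite measure. In higher dimensions the distribution
depends on the set, and we can determine its exact upper envelope. Put
\begin{equation}\label{eq:theta}
 \vartheta(\lambda)=4\sum_{k=0}^\infty\sech\bigl((2k+1)\pi\lambda\bigr).
\end{equation}

\begin{theorem}\label{thm:sets}
If $f\in L^1(\R^n)$ and $0\le f\le1$, then
\begin{equation}\label{eq:sets}
 \mu\{|R_jf|>\lambda\}\le\vartheta(\lambda)\|f\|_1,\qquad\lambda>0.
\end{equation}
For every $n\ge2$ and every $\lambda>0$, the constant
$\vartheta(\lambda)$ is optimal, even for indicator functions.
\end{theorem}

A Riemann sum shows that $\lambda\vartheta(\lambda)\to1$ as
$\lambda\downarrow0$. Apply \eqref{eq:sets} to $f/b$ and let
$b\to\infty$. It follows that
$\lambda\mu\{|R_jf|>\lambda\}\le\|f\|_1$ for bounded integrable $f\ge0$,
and that the restricted weak-type $(1,1)$ constant of $R_j$ is exactly
$1$ for $n\ge2$. On the line it is $2/\pi$.

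The results of \cite{IM,BHV,BHVp} suggest that the norm of $R_j$ between
the usual spaces is always that of $H$. This is false. For $0<p<1$, let
$\kappa_p(n)$ be the least constant in Kolmogorov's inequality
\[
 \|R_jf\|_{L^p(\T^n)}\le\kappa_p(n)\|f\|_{L^1(\T^n)}
\]
for trigonometric polynomials $f$. Davis \cite{Davis76} proved that
\begin{equation}\label{eq:davis}
 \kappa_p(1)^p=\frac1{2\pi}\int_0^{2\pi}|\sin t|^{-p}\,dt;
\end{equation}
see also \cite{Baernstein}.

\begin{theorem}\label{thm:kolmogorov}
For every $0<p<1$,
\[
 \kappa_p(1)<\kappa_p(2)=\kappa_p(3)=\cdots<\infty.
\]
The common value for $n\ge2$ is the best constant in
$\|Y_\infty\|_p\le\kappa\|X_\infty\|_1$ for bounded subordinate pairs.
\end{theorem}

The monotone map is built in Section~\ref{sec:map} and used in
Section~\ref{sec:bellman} to prove Theorem~\ref{thm:jensen}.
Section~\ref{sec:martingales} constructs the martingales.
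Section~\ref{sec:classical} contains the upper estimates on $\T^n$ and
$\R^n$, and Section~\ref{sec:sharpness} the converse statements and the
proof of Theorem~\ref{thm:kolmogorov}.

\section{Admissible functions and a monotone map}\label{sec:map}

\subsection{Regularization}

Let $u^\delta$ denote the convolution of $u$ with a smooth radial
probability density of radius $\delta$, obtained by dilating a fixed one.
If $u$ is admissible, then $u^\delta$ is smooth and admissible where it
is defined, and $u^\delta\downarrow u$ pointwise as $\delta\downarrow0$.
A continuous function is admissible precisely when it is subharmonic and
convex on horizontal segments. Hence convex functions are admissible, and
so is the maximum of two continuous admissible functions.

We say that $u:\R^2\to\R$ is \emph{regular} if
\begin{equation}\label{eq:regular}
 u(x,y)=qx^2+y^2+b(x,y),\qquad \inf u_{xx}>0,\qquad u_{xx}+u_{yy}\ge0,
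\end{equation}
where $q>0$ and $b$ is smooth and $L\Z^2$-periodic for some $L>0$.

\begin{lemma}\label{lem:regular}
Let $u$ be continuous and admissible near a compact convex set $K$. Then
$u$ is a uniform limit on $K$ of regular functions.
\end{lemma}

\begin{proof}
Let $d(z)=\dist(z,K)$, and choose $r>0$ so that $\{d\le2r\}$ lies in the
domain of $u$. Take $C>-\min_Ku$, and then $N>0$ with
$Nr-C>\max_{\{d\le2r\}}u$. Define $u_1=\max\{u,Nd-C\}$ on $\{d<2r\}$ and
$u_1=Nd-C$ on $\{d>r\}$. The two definitions agree on the overlap. The
function $u_1$ is admissible on $\R^2$, grows linearly, and equals $u$
near $K$. For large $C'$, the admissible function
$u_2=\max\{u_1,|z|^2-C'\}$ still equals $u$ near $K$, and it equals
$|z|^2-C'$ outside a compact set. Therefore
\[
 u_3:=u_2^\delta+\delta x^2=(1+\delta)x^2+y^2+c+b_0,
 \qquad b_0\in C_c^\infty(\R^2),
\]
with a constant $c$. Replace $b_0$ by $\sum_{k\in\Z^2}b_0(\cdot-Lk)$,
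where $L$ is so large that the summands have disjoint supports and those
with $k\ne0$ vanish on $K$. Every value of the Hessian of the new
function is a value of the Hessian of $u_3$. So the new function is
regular, and it equals $u_3$ on $K$. Finally, $u_3\to u$ uniformly on $K$
as $\delta\downarrow0$.
\end{proof}

\subsection{The partial Legendre transform}

Fix a regular $u$. The map $(x,y)\mapsto\zeta=(u_x(x,y),y)$ is a
diffeomorphism of $\R^2$. Define $v$ by
\[
 v(\zeta)=x\,u_x(x,y)-u(x,y),
\]
and write $v_i$, $v_{ik}$ for its derivatives in
$\zeta=(\zeta_1,\zeta_2)$. Differentiation gives
\begin{equation}\label{eq:legendre}
 v_1(\zeta)=x,\qquad v_2(\zeta)=-u_y(x,y),
\end{equation}
and
\[
 v_{11}=\frac1{u_{xx}},\qquad v_{12}=-\frac{u_{xy}}{u_{xx}},\qquad
 v_{22}=\frac{u_{xy}^2}{u_{xx}}-u_{yy}.
\]
In particular, the Hessian $D^2v$ is periodic with respect to the lattice
$\Gamma=2qL\Z\times L\Z$, and
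\begin{equation}\label{eq:MA}
 v_{11}>0,\qquad \det D^2v=-\frac{u_{yy}}{u_{xx}}\le1.
\end{equation}
This is the classical correspondence between the Laplace and
Monge--Amp\`ere equations in the plane. The function $v$ need not be
convex.

\subsection{The monotone map}

For symmetric $2\times2$ matrices, put
\[
 [S,B]=S_{11}B_{22}+S_{22}B_{11}-2S_{12}B_{12},
 \qquad\text{so that }[B,B]=2\det B.
\]

\begin{proposition}\label{prop:map}
There are a smooth $\Gamma$-periodic function $w>0$ and a smooth map
$\Phi:\R^2\to\R^2$ with $\Gamma$-periodic derivative such that the
symmetric part $S$ of $D\Phi$ is positive definite and
\begin{equation}\label{eq:map}
 \det S\ge w^2,\qquad [S,D^2v]=2w.
\end{equation}
\end{proposition}

\begin{proof}
We first solve the algebraic problem. Let $\mathfrak d=\det D^2v$ and
\[
 S^0=D^2v+\frac{2(1-\mathfrak d)}{v_{11}}
 \begin{pmatrix}0&0\\0&1\end{pmatrix}.
\]
By \eqref{eq:MA},
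\[
 S^0_{11}=v_{11}>0,\qquad \det S^0=2-\mathfrak d\ge1,\qquad
 [S^0,D^2v]=2\mathfrak d+2(1-\mathfrak d)=2.
\]
Thus $S=wS^0$ is positive definite and satisfies \eqref{eq:map} for every
$w>0$. It remains to choose $w$ so that $S$ is a symmetric gradient.

The operator $\mathcal A\varphi=[S^0,D^2\varphi]$ is elliptic on the torus
$\R^2/\Gamma$, with smooth coefficients. It has a positive invariant
density; we recall the standard argument. By the strong maximum
principle, the kernel of $\mathcal A$ consists of constants. Its index is
zero, so the kernel of $\mathcal A^*$ is spanned by one smooth function
$w$, and $\mathcal A\varphi=h$ is solvable whenever $\int hw=0$. If $w$
changed sign, we could take a smooth $h>0$ with $\int hw=0$. This is
impossible, since $\mathcal A\varphi\le0$ at a maximum of $\varphi$. So
we may assume $w\ge0$, and the strong maximum principle for nonnegative
solutions gives $w>0$.

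For $S=wS^0$, the equation $\mathcal A^*w=0$ reads
\[
 \partial_1^2S_{22}-2\partial_1\partial_2S_{12}+\partial_2^2S_{11}=0.
\]
This is Saint-Venant's compatibility condition. It says that there is a
function $\omega$ on $\R^2$ with
\[
 \partial_1\omega=\partial_2S_{11}-\partial_1S_{12},\qquad
 \partial_2\omega=\partial_2S_{12}-\partial_1S_{22}.
\]
The right sides are periodic with mean zero, so $\omega$ is periodic.
These two equations show that the vector fields
$(S_{11},S_{12}+\omega)$ and $(S_{12}-\omega,S_{22})$ have zero curl. Let
$\Phi_1$ and $\Phi_2$ be their potentials.
\end{proof}

\section{A Bellman estimate for every admissible function}
\label{sec:bellman}

We work in the setting \eqref{eq:operators}. A Killing field is
divergence free and commutes with $\Delta$. Hence $V$ is skew-symmetric
and preserves each eigenspace of $A$. The domain of $A$ is
$W^{1,2}=W^{1,2}(M)$, and $\|V\varphi\|_2\le\|A\varphi\|_2$. It follows
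that $R$ is a skew-adjoint contraction on $L^2(M)$ that commutes with
$A$. In particular, $R$ preserves smooth functions, and $Rf$ has mean
zero.

Fix a regular $u$, and let $v,w,\Phi,S$ be as in Section~\ref{sec:map}.
For $\zeta:M\to\R^2$ and a local orthonormal frame $(e_i)$, write
\[
 S(\zeta)[\nabla\zeta]=\sum_i S(\zeta)\,e_i\zeta\cdot e_i\zeta.
\]

\begin{lemma}\label{lem:energy}
For every $\zeta\in W^{1,2}(M;\R^2)$,
\begin{equation}\label{eq:energy}
 \int_M\Bigl(\Phi_1(\zeta)\,V[v_2(\zeta)]
       -\Phi_2(\zeta)\,V[v_1(\zeta)]\Bigr)d\mu
 \le\int_M\Phi(\zeta)\cdot A\zeta\,d\mu.
\end{equation}
\end{lemma}

\begin{proof}
The map $\Phi$ is Lipschitz, and $D^2v$ is bounded and continuous. So
both sides are continuous on $W^{1,2}$, and we may assume that the
components of $\zeta$ are finite sums of eigenfunctions. Put
$Z=e^{-tA}\zeta$. Then $\partial_t^2Z+\Delta Z=0$, the function $Z$ is
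bounded, and its derivatives decay exponentially as $t\to\infty$.
Integration by parts gives
\[
 \frac d{dt}\int_M\Phi(Z)\cdot\partial_tZ\,d\mu
 =\int_M\bigl(S(Z)\,\partial_tZ\cdot\partial_tZ
       +S(Z)[\nabla Z]\bigr)d\mu.
\]
Since $|V|\le1$ and $S>0$, we have
$S(Z)[\nabla Z]\ge S(Z)\,VZ\cdot VZ$. For all $\xi,\xi'\in\R^2$,
\[
 S\xi\cdot\xi+S\xi'\cdot\xi'\ge2\sqrt{\det S}\,|\det(\xi,\xi')|.
\]
Integrate in $t$, and use $\partial_tZ|_{t=0}=-A\zeta$ and
$\det S\ge w^2$. This yields
\begin{equation}\label{eq:dirichlet}
 \int_M\Phi(\zeta)\cdot A\zeta\,d\mu
 \ge\int_0^\infty\!\!\int_M2w(Z)\,|\det(\partial_tZ,VZ)|\,d\mu\,dt.
\end{equation}

The left side of \eqref{eq:energy} equals
$\int_Ma(\zeta)\cdot V\zeta\,d\mu$, where
$a=\Phi_1\nabla v_2-\Phi_2\nabla v_1$. In the curl of $a$ the third
derivatives of $v$ cancel, and \eqref{eq:map} gives
\[
 \partial_1a_2-\partial_2a_1=[S,D^2v]=2w.
\]
Therefore
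\[
 \partial_t\bigl(a(Z)\cdot VZ\bigr)-V\bigl(a(Z)\cdot\partial_tZ\bigr)
 =2w(Z)\det(\partial_tZ,VZ).
\]
The second term on the left has integral zero over $M$. Hence
\[
 \int_Ma(\zeta)\cdot V\zeta\,d\mu
 =-\int_0^\infty\!\!\int_M2w(Z)\det(\partial_tZ,VZ)\,d\mu\,dt.
\]
Comparison with \eqref{eq:dirichlet} proves the lemma.
\end{proof}

\begin{proposition}\label{prop:regular}
If $u$ is regular, then \eqref{eq:jensen} holds for every $f\in L^2(M)$.
\end{proposition}

\begin{proof}
For $\eps>0$ put $R_\eps=R(I+\eps A)^{-1}$. This operator is
skew-adjoint and maps $L^2$ boundedly into $W^{1,2}$, so it is compact on
$L^2$. Moreover,
\begin{equation}\label{eq:resolvent}
 (A-\eps\Delta)R_\eps\varphi=-V\varphi,\qquad\varphi\in W^{1,2}.
\end{equation}
Fix $m\in\R$. We minimize
\[
 J_\eps(f)=\int_Mu(f,R_\eps f)\,d\mu
\]
over all $f\in L^2(M)$ with mean $m$.

\emph{Existence.}
By \eqref{eq:regular}, $J_\eps(f)\ge q\|f\|_2^2-C$. So a minimizing
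sequence $f_k$ has a weakly convergent subsequence, whose limit $f_*$ has
mean $m$. Along it, $g_k=R_\eps f_k\to g_*=R_\eps f_*$ in $L^2$.
Convexity in $x$ gives
\[
 J_\eps(f_k)\ge\int_Mu(f_*,g_k)\,d\mu
       +\int_Mu_x(f_*,g_k)(f_k-f_*)\,d\mu.
\]
Since $\nabla u$ is Lipschitz, the first term tends to $J_\eps(f_*)$ and
the second to zero. Thus $f_*$ is a minimizer.

\emph{The Euler equation.}
Put $\rho=u_x(f_*,g_*)$ and $\eta=u_y(f_*,g_*)$; both belong to $L^2$.
For every $h\in L^2$ of mean zero, the first variation
$\langle\rho,h\rangle+\langle\eta,R_\eps h\rangle$ vanishes. Hence
\[
 \rho=R_\eps\eta+\text{constant}.
\]
It follows that $\zeta=(\rho,g_*)$ belongs to $W^{1,2}$. By
\eqref{eq:legendre}, $f_*=v_1(\zeta)$ and $\eta=-v_2(\zeta)$. As
$\nabla v$ is Lipschitz, these two functions also belong to $W^{1,2}$.
Then $\zeta\in W^{2,2}$, and \eqref{eq:resolvent} gives
\begin{equation}\label{eq:euler}
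 (A-\eps\Delta)\zeta_1=V[v_2(\zeta)],\qquad
 (A-\eps\Delta)\zeta_2=-V[v_1(\zeta)].
\end{equation}

\emph{The minimizer is constant.}
Pair \eqref{eq:euler} with $\Phi(\zeta)\in W^{1,2}$. We obtain
\[
 \int_M\Phi(\zeta)\cdot A\zeta\,d\mu
 +\eps\int_MS(\zeta)[\nabla\zeta]\,d\mu
 =\int_M\Bigl(\Phi_1(\zeta)\,V[v_2(\zeta)]
       -\Phi_2(\zeta)\,V[v_1(\zeta)]\Bigr)d\mu.
\]
By Lemma~\ref{lem:energy}, $\int_MS(\zeta)[\nabla\zeta]\,d\mu\le0$. Since
$S$ is positive definite, $\zeta$ is constant, and so is
$f_*=v_1(\zeta)$. Thus $f_*=m$ and $g_*=0$.

We have shown that $J_\eps(f)\ge u(m,0)$ for every $f$ of mean $m$. As
$\eps\downarrow0$, we have $R_\eps f\to Rf$ in $L^2$, and
\eqref{eq:jensen} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jensen}]
Let $K$ be the convex hull of the range of $(f,Rf)$. It is compact and
contains the barycenter $(\int f\,d\mu,0)$. For small $\delta$,
Lemma~\ref{lem:regular} and Proposition~\ref{prop:regular} prove
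\eqref{eq:jensen} for $u^\delta$. Let $\delta\downarrow0$ and use
monotone convergence.
\end{proof}

\section{Construction of the martingales}\label{sec:martingales}

The passage from a Jensen inequality to martingales follows the envelope
argument of Edgar \cite{Edgar} and of Bu and Schachermayer \cite{BS} for
analytic martingales. We allow one additional kind of step, in which only
the first coordinate moves.

Let $O\subset\R^2$ be bounded, convex and open. Put
\[
 \gamma_i(t)=(\cos t,\sin t)\quad(i\text{ odd}),\qquad
 \gamma_i(t)=(\cos t,0)\quad(i\text{ even}).
\]
A \emph{chain} in $O$ starting at $z$ is a map $\Xi:\T^k\to O$ of the form
\begin{equation}\label{eq:chain}
 \Xi(t_1,\dots,t_k)=z+\sum_{i=1}^kr_i(t_1,\dots,t_{i-1})\,\gamma_i(t_i),
\end{equation}
with bounded real Borel functions $r_i$. Its law is taken under Haar
measure.

\begin{lemma}\label{lem:chains}
Let $z_0\in O$, and let $\nu$ be a probability measure with compact
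support in $O$. Suppose that $\int u\,d\nu\ge u(z_0)$ for every bounded
admissible function $u$ on $O$. Then $\nu$ is a weak limit of laws of
chains in $O$ starting at $z_0$.
\end{lemma}

\begin{proof}
These laws form a convex set. Indeed, two chains can be padded to the
same length and preceded by two steps with $r_1=r_2=0$; the value of
$t_1$ then decides which chain to follow. If the lemma failed, the
Hahn--Banach theorem would give $\Psi\in C(\overline O)$ with
\begin{equation}\label{eq:separation}
 \int\Psi\,d\nu<\inf_\Xi\int\Psi(\Xi),
\end{equation}
where $\Xi$ ranges over the chains in $O$ starting at $z_0$.

For a bounded upper semicontinuous function $\varphi$ on $O$ and $i=1,2$,
put
\[
 T_i\varphi(z)=\inf\Bigl\{\int_\T\varphi(z+r\gamma_i(t))\,d\mu(t):
 r\in\mathbb Q,\ r\ge0,\ z+r\gamma_i(\T)\subset O\Bigr\}.
\]
Then $T_i\varphi$ is upper semicontinuous and
$\inf\varphi\le T_i\varphi\le\varphi$. Hence the functions
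$u_k=(T_1T_2)^k\Psi$ decrease to a bounded upper semicontinuous function
$u\le\Psi$. We have $u\le u_{k+1}\le T_iu_k$ for $i=1,2$, so monotone
convergence gives
\begin{equation}\label{eq:submean}
 u(z)\le\int_\T u(z+r\gamma_i(t))\,d\mu(t)
 \qquad\text{whenever }z+r\gamma_i(\T)\subset O.
\end{equation}
This holds first for rational $r$, and then for all $r$ by upper
semicontinuity. The case $i=1$ says that $u$ is subharmonic. The case
$i=2$ passes to $u^\delta$ and gives $\partial_x^2u^\delta\ge0$. So $u$
is admissible.

Given $\delta>0$, choose at each step the first rational number, in a
fixed enumeration, that comes within $\delta$ of the relevant infimum.
These choices are Borel. They define a chain $\Xi$ of length $2k$ starting
at $z_0$, with $\int\Psi(\Xi)\le u_k(z_0)+2k\delta$. Consequently
\[
 \inf_\Xi\int\Psi(\Xi)\le u(z_0)\le\int u\,d\nu\le\int\Psi\,d\nu,
\]
which contradicts \eqref{eq:separation}.
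\end{proof}

The law of a chain starting at $(m,0)$ is the terminal law of a
subordinate pair. To see this, run $k$ independent planar Brownian
motions $B^i$ in succession, each from the origin until it reaches a point
$e^{it_i}$ of the unit circle. During the $i$th run use the increment
$r_iB^i$ if $i$ is odd, and $r_i(\operatorname{Re}B^i,0)$ if $i$ is even.

\begin{lemma}\label{lem:closed}
Let $\nu_k$ be terminal laws of subordinate pairs, with uniformly bounded
second moments. If $\nu_k\to\nu$ weakly, then $\nu$ is the terminal law
of a subordinate pair.
\end{lemma}

\begin{proof}
Let $(X^k,Y^k)$ have terminal law $\nu_k$. By \eqref{eq:pair}, both
processes are constant on each interval on which $\langle X^k\rangle$ is
constant. A time change \cite[Chapter~V]{RY} therefore allows us to assume
that $\langle X^k\rangle_t=\min\{t,\tau_k\}$, where $\sup_k\E\tau_k<\infty$.
The Burkholder--Davis--Gundy inequality gives
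\begin{equation}\label{eq:fourth}
 \E|X^k_t-X^k_s|^4+\E|Y^k_t-Y^k_s|^4\le C|t-s|^2.
\end{equation}
Also $X_0^k=\int x\,d\nu_k$ converges. So the laws of $(X^k,Y^k,\tau_k)$
are tight on $C([0,\infty);\R^2)\times[0,\infty)$. By Skorokhod's theorem
we may assume that a subsequence converges almost surely, to
$(X,Y,\tau)$. The paths of $(X,Y)$ are constant after time $\tau$, and
$(X^k_\infty,Y^k_\infty)\to(X_\infty,Y_\infty)$. Thus the limit has
terminal law $\nu$. It is bounded in $L^2$ by Fatou's lemma.

For continuous $L^2$-bounded martingales, \eqref{eq:pair} says that $XY$
is a martingale and $X^2-Y^2$ is a submartingale. By \eqref{eq:fourth},
the squares of $X^k_t$ and $Y^k_t$ are uniformly integrable for each $t$.
Testing against bounded continuous functions of the past, we see that
these two properties and the martingale property of $(X,Y)$ pass to the
limit, in the natural filtration of $(X,Y)$.
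\end{proof}

The next proposition contains Theorem~\ref{thm:main}(a).

\begin{proposition}\label{prop:law}
In the setting \eqref{eq:operators}, for every $f\in L^2(M)$ the law of
$(f,Rf)$ is the terminal law of a subordinate pair with
$X_0=\int_Mf\,d\mu$.
\end{proposition}

\begin{proof}
Suppose first that $f$ is smooth, and let $O$ be an open disk containing
the range of $(f,Rf)$. By Theorem~\ref{thm:jensen} and
Lemma~\ref{lem:chains}, the law of $(f,Rf)$ is a weak limit of laws of
chains in $O$ starting at $(\int f\,d\mu,0)$. Lemma~\ref{lem:closed}
proves the assertion. For general $f$, approximate in $L^2$ by smooth
functions and use Lemma~\ref{lem:closed} again. The value of $X_0$ is
$\E X_\infty$.
\end{proof}

\section{Passage to the classical transforms}\label{sec:classical}

\begin{proof}[Proof of the direct part of Theorem~\ref{thm:transfer}]
Assume \eqref{eq:martingale-ineq}.

\emph{The torus.}
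Let $f$ be bounded with values in $\Lambda$, and let $(X,Y)$ be given by
Proposition~\ref{prop:law}. Then $X$ is bounded and $X_\infty\in\Lambda$.
Let $Y^N$ be $Y$ stopped when $|Y|$ first reaches $N$; we do not stop $X$.
Then $(X,Y^N)$ is a bounded subordinate pair, and almost surely
$Y^N_\infty=Y_\infty$ for large $N$. Fatou's lemma gives
\eqref{eq:riesz-ineq}.

\emph{Euclidean space.}
We periodize as in \cite[Section~5]{BHVp}. Let $R_{j,\ell}$ be the Riesz
transform on the torus of side $\ell$, and let $f_\ell$ be the
periodization of $f$. For large $\ell$, the torus inequality and the
assumption $\alpha(0)=0$ give, after scaling,
\begin{equation}\label{eq:large-torus}
 \int_{[-\ell/2,\ell/2)^n}\beta(f,R_{j,\ell}f_\ell)\,d\mu
 \le\int_{\R^n}\alpha(f)\,d\mu.
\end{equation}
For $\varphi\in C_c^\infty(\R^n)$, the Fourier series of
$R_{j,\ell}\varphi_\ell$ is a Riemann sum for the Fourier integral of
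$R_j\varphi$, and it converges to $R_j\varphi$ locally uniformly as
$\ell\to\infty$. All the operators are $L^2$ contractions. Approximating
$f$ by such functions with a common support, we get
$R_{j,\ell}f_\ell\to R_jf$ in $L^2_{\rm loc}$. Pass to an almost
everywhere convergent subsequence in \eqref{eq:large-torus}, and use
lower semicontinuity and Fatou's lemma.
\end{proof}

For a subordinate pair and a smooth function $u$, It\^o's formula shows,
as in \cite{BW}, that the finite-variation part of $u(X,Y)$ is
\begin{equation}\label{eq:ito}
 \frac12\int u_{xx}\,d\bigl(\langle X\rangle-\langle Y\rangle\bigr)
 +\frac12\int(u_{xx}+u_{yy})\,d\langle Y\rangle.
\end{equation}
It is nondecreasing when $u$ is admissible.

Let $h_\lambda(x,y)$ be the probability that planar Brownian motion
started at $(x,y)$ leaves the rectangle $(0,1)\times(-\lambda,\lambda)$
through a horizontal side. Separation of variables gives
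\begin{equation}\label{eq:rectangle}
 h_\lambda(x,y)=\frac4\pi\sum_{k\ \mathrm{odd}}
 \frac{\sin(k\pi x)\cosh(k\pi y)}{k\cosh(k\pi\lambda)},
 \qquad \partial_xh_\lambda(0,0)=\vartheta(\lambda),
\end{equation}
where the sum is over positive odd integers.

\begin{lemma}\label{lem:rectangle}
If $(X,Y)$ is a subordinate pair with $0\le X_\infty\le1$, then
\[
 \Prob(|Y_\infty|>\lambda)\le h_\lambda(X_0,0)
 \le\vartheta(\lambda)\,\E X_\infty.
\]
\end{lemma}

\begin{proof}
Let $p_t(x)$ be the probability that linear Brownian motion started at
$x$ stays in $(0,1)$ until time $t$. Then
$\partial_x^2p_t=2\partial_tp_t\le0$. Conditioning on the time at which
the vertical coordinate reaches $\pm\lambda$ expresses
$h_\lambda(\cdot,y)$ as an average of the functions $p_t$. So $h_\lambda$
is concave in $x$, and $-h_\lambda$ is admissible. Concavity and
\eqref{eq:rectangle} also give the second inequality.

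For $0<\delta<1/2$, consider the subordinate pair
$X'=\delta+(1-2\delta)X$, $Y'=(1-2\delta)Y$. Stop it when $|Y'|$ reaches
$\lambda$. It stays in $[\delta,1-\delta]\times[-\lambda,\lambda]$, where
$h_\lambda$ is smooth by reflection. By \eqref{eq:ito},
$h_\lambda(X',Y')$ is a bounded nonnegative supermartingale. Its limit is
$1$ on the event $\{(1-2\delta)|Y_\infty|\ge\lambda\}$. Hence this event
has probability at most $h_\lambda(X'_0,0)$. Let $\delta\downarrow0$.
\end{proof}

Apply Theorem~\ref{thm:transfer} with $\Lambda=[0,1]$,
$\alpha=\vartheta(\lambda)x$ and $\beta=\one_{\{|y|>\lambda\}}$. This
proves \eqref{eq:sets} for compactly supported $f$. The general case
follows by truncating the support, since the truncations converge in
$L^2$.

\section{Sharpness}\label{sec:sharpness}

We may take $j=1$. Chains are realized on the torus by widely separated
frequencies, following Bourgain \cite{Bourgain} and Geiss,
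Montgomery-Smith and Saksman \cite{GMS}. The second coordinate of $\T^n$
supplies the steps in which only $X$ moves.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $(X,Y)$ be a bounded subordinate pair, and let $O$ be an open disk
containing the closure of its range. If $u$ is bounded and admissible on
$O$, then \eqref{eq:ito}, applied to $u^\delta$, gives
$\E u(X_\infty,Y_\infty)\ge u(X_0,0)$ in the limit. By
Lemma~\ref{lem:chains}, it suffices to approximate the law of a chain
$\Xi=(F,G)$ in $O$ starting at $(X_0,0)$, with bounds depending only on
$O$.

The Fej\'er means of $\Xi$ on $\T^k$ converge to $\Xi$ in $L^2$, take
values in $\overline O$, and have the form \eqref{eq:chain}. We may
therefore assume that the $r_i$ are trigonometric polynomials. For
$l\in\Z^k\setminus\{0\}$, let $i(l)$ be the index of the last nonzero
entry of $l$. Formula \eqref{eq:chain} shows that $\widehat G(0)=0$ and
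$\widehat G(l)=\sigma(l)\widehat F(l)$, where
\[
 \sigma(l)=-\sqrt{-1}\,\sgn l_{i(l)}\quad(i(l)\text{ odd}),\qquad
 \sigma(l)=0\quad(i(l)\text{ even}).
\]
For a large integer $N$, define $t^N:\T^n\to\T^k$ by $t^N_i=N^ix_1$ for
odd $i$ and $t^N_i=N^ix_2$ for even $i$. Put $f_N=F\circ t^N$. The
frequency $l$ becomes
\[
 \xi_N(l)=\Bigl(\sum_{i\ \mathrm{odd}}l_iN^i,\
       \sum_{i\ \mathrm{even}}l_iN^i,\ 0,\dots,0\Bigr).
\]
For fixed $l\ne0$, this vector is nonzero when $N$ is large, and the
multiplier of $R_1$ at $\xi_N(l)$ tends to $\sigma(l)$. The first fact
shows that the law of $t^N$ tends to Haar measure. The second shows that
$R_1f_N-G\circ t^N\to0$ uniformly. Hence the laws of $(f_N,R_1f_N)$
converge to the law of $\Xi$, and for large $N$ their supports lie within
distance $1$ of $O$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:transfer}]
Let $n\ge2$.

\emph{From the torus to martingales.}
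Take a bounded subordinate pair with $X_\infty\in\Lambda$, and let $f_k$
be given by Theorem~\ref{thm:main}(b). Then $\dist(f_k,\Lambda)\to0$ in
$L^2$. Replace each value of $f_k$ by a nearest point of $\Lambda$,
choosing the smaller one in case of a tie. This changes $f_k$ and
$R_1f_k$ by $o(1)$ in $L^2$, so the limit law is unchanged. The new
functions are uniformly bounded, and the integrals of $\alpha(f_k)$
converge to $\E\,\alpha(X_\infty)$. Since $\beta$ is nonnegative and lower
semicontinuous, \eqref{eq:riesz-ineq} implies \eqref{eq:martingale-ineq}.

\emph{From Euclidean space to the torus.}
Let $f$ be bounded and periodic, with values in $\Lambda$, and let $g$ be
its periodic Riesz transform. Put
\[
 P_N=[0,2\pi N^2]\times[0,2\pi N]^{n-1},\qquad F_N=f\one_{P_N}.
\]
We claim that
\begin{equation}\label{eq:boxes}
 \|R_1F_N-g\one_{P_N}\|_{L^2(\R^n)}^2=o\bigl(\mu(P_N)\bigr).
\end{equation}
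By linearity, density and the $L^2$ contraction, it is enough to check
this for the exponentials $e^{ik\cdot x}$, $k\in\Z^n$. Remove the
modulation and rescale $P_N$ to $P_1$. The operator acting on
$\one_{P_1}$ then has multiplier
\[
 \xi\longmapsto\mathfrak m\bigl(k+(\xi_1/N^2,\xi'/N)\bigr),
 \qquad\mathfrak m(\xi)=-i\xi_1/|\xi|.
\]
If $k\ne0$, this tends to $\mathfrak m(k)$. If $k=0$, it equals
$\mathfrak m(\xi_1/N,\xi')$, which tends to zero almost everywhere because
$n\ge2$. Plancherel's theorem proves \eqref{eq:boxes}. So the law of
$(F_N,R_1F_N)$ under normalized measure on $P_N$ tends to the law of
$(f,g)$. Divide the Euclidean inequality for $F_N$ by $\mu(P_N)$ and let
$N\to\infty$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:sets}]
Let $n\ge2$, and suppose that \eqref{eq:sets} holds for indicator
functions with a constant $C$ in place of $\vartheta(\lambda)$. By
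Theorem~\ref{thm:transfer} with $\Lambda=\{0,1\}$, we have
$\Prob(|Y_\infty|>\lambda)\le CX_0$ for all bounded subordinate pairs with
$X_\infty\in\{0,1\}$. Take $0<m<1$ and $\lambda'>\lambda$. Run planar
Brownian motion from $(m,0)$ until it leaves
$(0,1)\times(-\lambda',\lambda')$, and then let the first coordinate
continue alone until it reaches $0$ or $1$. This pair gives
$h_{\lambda'}(m,0)\le Cm$. Let $m\downarrow0$ and then
$\lambda'\downarrow\lambda$ to obtain $C\ge\vartheta(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kolmogorov}]
Let $\kappa$ be the best constant for bounded subordinate pairs. It is
finite, by the martingale weak-type $(1,1)$ inequality
\cite{Janakiraman}. The pair associated with a trigonometric polynomial
is bounded, so Theorem~\ref{thm:main} gives $\kappa_p(n)=\kappa$ for
$n\ge2$. To prove that $\kappa>\kappa_p(1)$, we insert one horizontal step
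into Davis's extremal Brownian motion.

Let $D=\mathbb C\setminus\{iy:|y|\ge1\}$. For planar Brownian motion
$(X,Y)$ with exit time $\tau$ from $D$, put
\[
 h(z)=\E_z|Y_\tau|^p,\qquad k(z)=\operatorname{Re}\sqrt{1+z^2},
 \qquad z=x+iy\in D.
\]
The conformal map $\zeta\mapsto2\zeta/(1-\zeta^2)$ from the unit disk onto
$D$ has boundary values $i/\sin t$. So $h$ corresponds to the Poisson
integral of $|\sin t|^{-p}$. It is finite and harmonic, it has boundary
value $y^p$ at $iy$ for $y>1$, and $h(0)=\kappa_p(1)^p$ by
\eqref{eq:davis}. The function $k$ is harmonic, vanishes on $\partial D$,
and satisfies $k(0)=1$. Moreover $k(z)\ge|x|$, because
$2k^2=|1+z^2|+1+x^2-y^2$ and $|1+z^2|\ge x^2+y^2-1$.

Put $\psi=h-p\,h(0)k$, and fix $y_0>1$. To the right of the slit, near
$iy_0$, the harmonic function $\psi-\operatorname{Re}(-iz)^p$ has zero
boundary values. By reflection, $\psi$ is smooth up to the slit from that
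side, and
\[
 \psi_{xx}(0^+,y_0)=-\psi_{yy}(0^+,y_0)=p(1-p)y_0^{p-2}>0.
\]
Hence there are a closed disk $B$ and $\delta>0$ such that
$B+[-\delta,\delta]\subset D$ and $\psi_{xx}>0$ on this set.

Choose a bounded domain $D_0$ containing $0$ and $B$, with closure in $D$.
Run Brownian motion from $0$ until it hits $B$ or leaves $D_0$. In the
first case, which has positive probability, let $X$ continue alone until
it has moved by $\pm\delta$. Call the resulting position $W$, and write
\[
 \E k(W)=1+a,\qquad \E h(W)=h(0)+b.
\]
Strict convexity of $\psi$ along the horizontal step gives
$\E\psi(W)>\psi(0)$, that is, $b>p\,h(0)a$. Also $1+a>0$, since $k>0$
in $D$.

Finally, run planar Brownian motion from $W$ until it leaves $D_N$, where
the bounded domains $D_N$ increase to $D$, have closure in $D$, and
contain the range of $W$. We obtain bounded subordinate pairs $(X^N,Y^N)$
with
\[
 \E|X^N_\infty|\le\E k(X^N_\infty+iY^N_\infty)=1+a,\qquad
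 \liminf_{N\to\infty}\E|Y^N_\infty|^p\ge h(0)+b;
\]
the second estimate is Fatou's lemma. Since $(1+a)^p\le1+pa$,
\[
 \kappa^p\ge\frac{h(0)+b}{(1+a)^p}
 >h(0)\,\frac{1+pa}{(1+a)^p}\ge\kappa_p(1)^p.\qedhere
\]
\end{proof}

\begin{remark}[Spheres and Lie groups]
Proposition~\ref{prop:law} applies to $V=x_i\partial_k-x_k\partial_i$ on
the unit sphere, and to a unit left-invariant field on a compact connected
Lie group with a bi-invariant metric. The $L^p$ estimates for these Riesz
transforms were studied by Arcozzi \cite{Arcozzi}. By \cite{Janakiraman},
the transforms also satisfy
\[
 \lambda^p\mu\{|Rf|>\lambda\}\le K_p\|f\|_p^p,
 \qquad f\in L^2(M),\quad1\le p\le2.
\]
The product structure assumed in \cite{BHV} is not needed.
\end{remark}

\begin{remark}[What is not determined]
Theorem~\ref{thm:transfer} identifies a best constant for $R_j$, $n\ge2$,
with the value of a control problem in the plane, but it does not solve
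that problem. This applies to the weak-type $(p,p)$ constants for $p>2$,
and to $\kappa_p(2)$, for which we have no closed formula.
Proposition~\ref{prop:map} depends on the pair $(f,Rf)$ taking values in a
plane. We make no claim for complex-valued inputs or for the vector
$(R_1f,\dots,R_nf)$.
\end{remark}

\end{document}
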